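\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,mathtools,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Energy dissipation with vorticity of distinguished sign]{Energy dissipation for the two-dimensional \\ Euler equations with vorticity \\ of distinguished sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weak solutions of the unforced two-dimensional Euler equations with non-negative vorticity need not conserve energy. For every $p<9/8$, we construct solutions with non-negative, compactly supported vorticity in $L^p$, whose energy follows any prescribed $C^1$ profile up to an additive constant. The vorticity is transported by the flow. As a consequence, solutions with non-increasing energy are not unique in the Delort class. The solutions consist of infinitely many nested rings of vortex patches, which are locked in resonance and carry energy to a single point. We obtain them from finite chains of rings, by removing energy at the smallest scale while keeping a uniform decay of the structure function.
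\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Shear layers at high Reynolds number often carry vorticity of a single sign, and roll up into vortices which all turn in the same direction. Their idealized motion in the plane is described by the \emph{incompressible Euler} equations,
\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
\partial_t u+u\cdot\nabla u+\nabla \mathsf p&=0,\\
\operatorname{div}u&=0,\\
u|_{t=0}&=\overline u .
\end{aligned}
\right.
\end{equation}
The velocity $u$ is recovered from the vorticity $\omega=\operatorname{curl}u$ by the Biot--Savart law $u=K\ast\omega$, with $K(x)=x^\perp/(2\pi|x|^2)$. For rough flows, \eqref{eq:euler} is understood as follows.

\begin{definition}\label{def:weak}
A divergence-free field $u\in L^\infty([0,T);L^2_{\mathrm{loc}}(\R^2))$ is a \emph{weak solution} of \eqref{eq:euler}, if
\[
\int_0^T\!\!\int_{\R^2}u\cdot\partial_t\phi+(u\otimes u):\nabla\phi\,dx\,dt=-\int_{\R^2}\overline u\cdot\phi(x,0)\,dx
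\]
for every divergence-free $\phi\in C_c^\infty(\R^2\times[0,T);\R^2)$.
\end{definition}

A flow with non-zero total circulation is not square-integrable at infinity. As usual \cite{MB}, we therefore measure its \emph{energy} by
\[
E(\omega)=-\frac1{4\pi}\iint\log|x-y|\,\omega(x)\,\omega(y)\,dx\,dy .
\]
For two compactly supported vorticities with the same circulation, an integration by parts gives $E(\omega)-E(\omega')=\lim_{R\to\infty}\frac12\int_{B_R}(|u|^2-|u'|^2)\,dx$. Thus, changes of $E$ are changes of kinetic energy.

\subsection{Existence and uniqueness results}
Solutions with bounded vorticity are unique \cite{Yud}. Weak solutions exist for vorticity in $L^1\cap L^p$, $p>1$ \cite{DM}. By the theorem of Delort \cite{Delort}, see also \cite{Majda}, they also exist when the vorticity is a non-negative measure in $H^{-1}_{\mathrm{loc}}$. We refer to weak solutions whose vorticity remains such a measure as the \emph{Delort class}. The sign condition prevents the vorticity from concentrating at points, and this is the basis of the existence proof. It has remained open whether it also enforces conservation of energy, or uniqueness.

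Convex integration yields non-unique solutions with non-increasing energy for many data, including vortex sheets \cite{Sz} and power-law vortices \cite{Mengual}. However, the vorticity of these solutions is not known to be a measure at positive times. Vishik \cite{Vishik} proved non-uniqueness with $L^p$ vorticity in the presence of a force. In the opposite direction, Galeati \cite{Galeati} proved well-posedness for a residual set of $L^2$ data.

\subsection{Conservation of energy}
Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy \cite{CLNS} showed on the torus that every weak solution with vorticity bounded in $L^{3/2}$ conserves energy. They also showed that any $p>1$ suffices for vanishing viscosity limits, see further \cite{CCS}. For measure vorticity of distinguished sign, the viscous dissipation is known to vanish in the inviscid limit \cite{DRP,ELN}.

The closest result to ours is due to Bru\`e, Colombo and Kumar \cite{BCK}. By convex integration, they constructed non-conservative and non-unique solutions on the torus, with vorticity in $L^p$ for $p<1+1/6500$. Their building blocks are vortex dipoles, so that arbitrarily large vorticity of both signs is essential. Both signs are also needed for the bursts of point vortices in \cite{GP}, which moreover have infinite local energy. We are not aware of any earlier non-conservative solution with non-negative vorticity.

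\subsection{Structure functions}
In their work on statistical solutions, Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} showed that approximate solutions are strongly compact, once their second-order \emph{structure function} decays uniformly at small scales and they have some weak regularity in time. Quadratic quantities then converge, and the limit solves the equations. In \cite{LMP2,Lan}, this criterion was used to study when energy is conserved.

A similar criterion appears in our passage to the limit. Suppose that energy is removed from an approximate solution at a fixed rate, by a device acting at a scale which tends to zero. The device disappears from the limiting equations. If the structure function decays uniformly, then the small scales cannot have supplied the energy, and the loss is inherited by the limit. The difficulty is to find flows which bring energy to the device quickly enough to maintain this decay.

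\subsection{Aims and scope of this article}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $1<p<9/8$ and $G\in C^1([0,1])$. There exists a weak solution $u=K\ast\omega\in C([0,1];L^2_{\mathrm{loc}})$ of \eqref{eq:euler}, such that
\begin{enumerate}
\item $\omega(t)$ is non-negative, supported in a fixed ball, and bounded in $L^p$;
\item $\omega$ is a sum of disjoint vortex patches, which accumulate only at the origin and are transported by the flow of $u$;
\item $E(\omega(t))-E(\omega(0))=G(t)-G(0)$ for all $t\in[0,1]$.
\end{enumerate}
\end{theorem}

By (2), the distribution function of the vorticity is conserved, although the energy is not.

\begin{corollary}[Non-uniqueness in the Delort class]\label{cor:nonuniq}
Let $1<p<9/8$. There is a non-negative, compactly supported $\overline\omega\in L^p$ with the following property. For every $s\in[0,1]$, there is a global weak solution with initial vorticity $\overline\omega$, whose vorticity is non-negative, bounded in $L^1\cap L^p$, and satisfies $E(\omega(t))=E(\overline\omega)-\min(t,s)$.
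\end{corollary}

To prove these results, we will
\begin{itemize}
\item consider nested rings of point vortices, in which any three consecutive rings are in resonance,
\item use the energy below the scale of each ring, a discrete analogue of the structure function, as a coordinate in which the resonant state is hyperbolic,
\item replace the point vortices by patches, remove energy from the innermost ring, and select initial data for which the whole chain stays in resonance.
\end{itemize}
Resonances of three orbits are classical in celestial mechanics, as is the averaging method that we apply to them \cite{AKN}. Energy transfer along a chain of resonances appears in \cite{CKSTT} for the Schr\"odinger equation. The selection of the data uses Wa\.zewski's principle \cite{Waz}, and our confinement estimate for patches follows ideas of \cite{ISG,Meyer}.

Section \ref{sec:compact} contains the compactness criterion, and section \ref{sec:chain} the analysis of the chain. The approximate solutions are constructed in section \ref{sec:approx}, and we pass to the limit in section \ref{sec:limit}. Two technical proofs are given in the appendices.

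\section{Structure functions and compactness}\label{sec:compact}

\subsection{Notation}
We identify $\R^2$ with $\mathbb C$, so that $x^\perp=\ii x$, and we write $\nabla^\perp=(-\partial_2,\partial_1)$. A prime denotes a time derivative. The structure function of a velocity field is
\[
S_r(u)=\left(\int_{\R^2}\fint_{B_r(0)}|u(x+h)-u(x)|^2\,dh\,dx\right)^{1/2}.
\]
Since $K$ is odd, symmetrization gives, for $\omega\ge0$,
\begin{equation}\label{eq:sym}
\left|\int\nabla\varphi\cdot(K\ast\omega)\,\omega\,dx\right|\le C\|\nabla^2\varphi\|_{L^\infty}\|\omega\|_{L^1}^2 .
\end{equation}
Here, it suffices to take the supremum over the convex hull of the support of $\omega$.

\subsection{Compactness}
We need the following deterministic version of the compactness and Lax--Wendroff theorems of \cite{LMP}.

\begin{proposition}\label{prop:compact}
Let $1<p<2$. Let $\omega^n(t)\ge0$, $t\in[0,T]$, be bounded functions such that $\|\omega^n(t)\|_{L^p}$ and $\int(1+|x|^2)\,\omega^n(t)\,dx$ are uniformly bounded, and set $u^n=K\ast\omega^n$. Assume that there are $c_n\to0$ with
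\begin{equation}\label{eq:consistent}
\left|\frac{d}{dt}\int\varphi\,\omega^n\,dx-\int\nabla\varphi\cdot u^n\,\omega^n\,dx\right|\le c_n\|\varphi\|_{C^2}
\end{equation}
for all $\varphi\in C^2_b$. Then, along a subsequence, $u^n\to u=K\ast\omega$ in $C([0,T];L^2_{\mathrm{loc}})$, and $u$ is a weak solution. Moreover, $\omega^n(t)\rightharpoonup\omega(t)$ in $L^1\cap L^p$ and $E(\omega^n(t))\to E(\omega(t))$ for every $t$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} Let $1/q=3/2-1/p$, so that $1<q<2$. By scaling, $\|K(\cdot+h)-K\|_{L^q}=C|h|^{2/q-1}$. Young's inequality gives the uniform decay
\[
S_r(u^n(t))\le Cr^{2-2/p}.
\]
If $u^n_r$ denotes the mollification at scale $r$, then $\|u^n-u^n_r\|_{L^2}\le CS_r(u^n)$. For fixed $r$, the field $u^n_r$ is the convolution of $\omega^n$ with a kernel whose derivatives are bounded. By \eqref{eq:sym} and \eqref{eq:consistent}, it is bounded and Lipschitz in $(x,t)$, uniformly in $n$. The Arzel\`a--Ascoli theorem now shows that $u^n$ is precompact in $C([0,T];L^2_{\mathrm{loc}})$. The weak convergence of the vorticities, and $u=K\ast\omega$, follow from the uniform bounds.

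\textbf{Step 2:} Every test field in definition \ref{def:weak} has the form $\nabla^\perp\varphi$, with compactly supported $\varphi$. We have $\int\varphi\,\omega^n=-\int u^n\cdot\nabla^\perp\varphi$ and $\int\nabla\varphi\cdot u^n\omega^n=-\int(u^n\otimes u^n):\nabla\nabla^\perp\varphi$. Hence, we can pass to the limit in \eqref{eq:consistent}.

Finally, the contribution of $|x-y|<r$ to $E(\omega^n)$ is uniformly small as $r\to0$, by the $L^p$ bound. So is that of $|x-y|>1/r$, by the moment bound. The remaining part converges by weak convergence.
\end{proof}

\section{A resonant chain of vortex rings}\label{sec:chain}

\subsection{Parameters}
Given $p<9/8$, we choose $\alpha\in(1/3,1/2)$ and $\beta>3/2$ such that
\begin{equation}\label{eq:exponents}
\alpha p>(p-1)(1+\alpha+2\beta).
\end{equation}
This is possible, since for $\alpha=1/2$ and $\beta=3/2$ the inequality reads $p<9/8$. Let $\lambda$ be a large integer, which will be fixed in lemma \ref{lem:hyp}, and set
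\[
\kappa=\lambda^{-\alpha},\qquad \rho=(\kappa/\lambda)^{1/2},\qquad \Gamma_j=\kappa^j .
\]
After a small change of $\alpha$, we may assume that $\kappa$ is transcendental. Note that
\begin{equation}\label{eq:ratios}
\kappa^2\lambda>1,\qquad \kappa^2<\rho,\qquad \kappa^2\le\lambda^{-2/3}.
\end{equation}
Next, we choose an integer $k$, sufficiently large in terms of the previous parameters, and set $\eps=\rho^k$.

The constants in $O(\cdot)$ are absolute. We write $O_\ast(X)$ for a quantity bounded by $Ck^CX$, with $C$ depending only on $\lambda$ and $\kappa$. In particular, $O_\ast(\eps^a)\to0$ as $k\to\infty$, for any $a>0$. No constant depends on the number of rings.

\subsection{The point vortex system}
Let $n\ge2$. For $0\le j\le n$, \emph{ring $j$} consists of $k$ vortices of circulation $2\pi\Gamma_j/k$, located at $z_je^{2\pi\ii l/k}$, $0\le l<k$. A further vortex of circulation $2\pi\sum_{j>n}\Gamma_j$ sits at the origin. We write
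\[
z_j=e^{\ell_j+\ii\theta_j},\quad s_j=|z_j|^2,\quad \xi_j=\ell_{j+1}-\ell_j-\log\rho,\quad \chi_j=k(\theta_{j+1}-\theta_j),
\]
with real angles $\theta_j$, and we work in the region
\[
\cU=\{|\ell_0|\le1,\ \|\xi\|_\infty\le\eps^{1/2}\}.
\]
Set $w_j=(z_{j+1}/z_j)^k=\eps e^{k\xi_j+\ii\chi_j}$, $w_{il}=w_i\cdots w_{l-1}$, and $g(w)=w/(1-w)$. Summing the Biot--Savart law over each ring, we find the equations of motion
\begin{equation}\label{eq:pv}
(\log z_j)'=\frac{\ii\,\overline{m}_j}{s_j},\qquad
m_j=M_j+\sum_{j<l\le n}\Gamma_l\,g(w_{jl})-\sum_{i<j}\Gamma_i\,g(w_{ij}),
\end{equation}
where $M_j=\frac{k-1}{2k}\Gamma_j+\sum_{l=j+1}^\infty\Gamma_l=\kappa^jM_0$.

Thus, ring $j$ rotates with angular velocity close to $\Omega_j:=M_j/s_j$, and $\Omega_{j+1}/\Omega_j=\lambda e^{-2\xi_j}$. By \eqref{eq:ratios}, we have
\begin{equation}\label{eq:capacity}
\Gamma_j^2\,\Omega_j\ge1/C\quad\text{on }\cU .
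\end{equation}
The left-hand side is the natural unit of energy flux at ring $j$. The lower bound is what allows the inner rings to transmit a fixed power. When $\xi=0$, the leading-order motion leaves the \emph{resonant angles}
\[
\sigma_j=\lambda\chi_j-\chi_{j+1},\qquad 0\le j\le n-2,
\]
unchanged.

\subsection{The energy below a given scale}
Up to a constant and a factor $2\pi$, the interaction energy of the rings $j,\dots,n$ and the central vortex is
\[
\cE_j=-\sum_{l=j}^n\Gamma_lM_l\,\ell_l-\frac1k\sum_{j\le i<l\le n}\Gamma_i\Gamma_l\log|1-w_{il}| .
\]
Its differential is
\begin{equation}\label{eq:dE}
d\cE_j=-\sum_{l=j}^n\Gamma_l\Re\big((m_l+c_{jl})\,d\log z_l\big),\qquad c_{jl}=\sum_{i<j}\Gamma_i\,g(w_{il}).
\end{equation}
Along \eqref{eq:pv}, we therefore have
\begin{equation}\label{eq:flux}
\cE_j'=\sum_{l=j}^n\frac{\Gamma_l}{s_l}\Im(c_{jl}\overline m_l).
\end{equation}
Every term on the right contains an interaction across the gap between rings $j-1$ and $j$. This locality is the reason for working with $\cE_j$. The next proposition, proved in appendix \ref{app:normal}, removes the fast oscillations from $\cE_j$ and $\sigma_j$.

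\begin{proposition}\label{prop:normal}
There are smooth functions $\tilde\ell_j,\tilde\sigma_j$ on $\cU$ with the following properties. Let $\tilde\xi_j$, $\tilde\Omega_j$ be defined like $\xi_j$, $\Omega_j$, but in terms of $\tilde\ell$, and set $\tilde\cE_j=-\sum_{l=j}^n\Gamma_lM_l\tilde\ell_l$.
\begin{enumerate}
\item The functions $\tilde\ell_j-\ell_j$, $\tilde\sigma_j-\sigma_j$ and $F_j:=\Gamma_j^{-2}(\tilde\cE_j-\cE_j)$ depend only on $(\xi,\chi)$. They are $O_\ast(\eps)$, and so are the sums of the moduli of their first derivatives. The last two involve only rings whose index differs from $j$ by at most a constant depending on $\lambda$.
\item Along \eqref{eq:pv},
\[
\tilde\cE_j'=\Omega_j(\tau_{j-1}-\tau_{j-2})+\Gamma_j^2\Omega_j\,O_\ast\big(\eps^{\lambda+1}(\eps+\|\xi\|_\infty)\big).
\]
Here, $\tau_i=c\,\Gamma_{i+1}\Gamma_{i+2}\,\eps^{\lambda+1}\sin\sigma_i$ for $0\le i\le n-2$, and $\tau_i=0$ otherwise. The real number $c$ does not depend on $i$ or $n$, and has a non-zero limit as $k\to\infty$.
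\item Along \eqref{eq:pv},
\[
\tilde\sigma_j'=2k\,\tilde\Omega_{j+2}\,Y_j(\tilde\xi)+\Omega_j\,O_\ast(\eps^{\lambda+1}).
\]
Here, $Y_j(\xi)=\xi_{j+1}-\xi_j/\lambda+R_j(\xi)$, with $R_j(0)=O_\ast(\eps)$ and $\sum_i|\partial_iR_j|=O_\ast(\eps^{1/2})$ for $\|\xi\|_\infty\le2\eps^{1/2}$.
\end{enumerate}
\end{proposition}

\subsection{Hyperbolic coordinates}
By the contraction principle, there is $\xi^\ast$ with $\xi^\ast_0=0$, $\|\xi^\ast\|_\infty=O_\ast(\eps)$ and $Y_j(\xi^\ast)=0$ for $0\le j\le n-2$. Let
\[
C_j=\sum_{l=j}^n\Gamma_lM_l=\Gamma_jM_j(1+O(\kappa^2)),\qquad L_j=-\tilde\cE_j/C_j .
\]
Then $L_j$ is a weighted mean of $\tilde\ell_j,\dots,\tilde\ell_n$. Hence, $L_{j+1}-L_j$ is an affine function of $\tilde\xi$. Subtracting its value at $\xi^\ast$, we obtain
\[
\eta_j:=\Big(1-\frac{C_{j+1}}{C_j}\Big)\sum_{l=j}^{n-1}\frac{C_{l+1}}{C_{j+1}}\,(\tilde\xi_l-\xi^\ast_l),\qquad 0\le j\le n-1 .
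\]
Since $C_{l+1}\le\kappa^2C_l$, we have
\begin{equation}\label{eq:eta}
\eta=(I+O(\kappa^2))(\tilde\xi-\xi^\ast)
\end{equation}
in the operator norm associated with $\|\cdot\|_\infty$.

Let $\sigma^\ast=0$ if $c>0$, and $\sigma^\ast=\pi$ if $c<0$. Set
\[
c_1=|c|\,\Gamma_0/M_1,\qquad \mu=\big(c_1\eps^{\lambda+1}/2k\big)^{1/2},\qquad h=\eps^{1/2},
\]
and define, for $0\le j\le n-2$,
\[
\zeta_j^\pm=\frac{\tilde\sigma_j-\sigma^\ast}{h}\pm\frac{\eta_{j+1}}{\mu h}.
\]
Our goal is to keep the chain in the set
\[
\cB=\cU\cap\big\{\|\zeta^+\|_\infty\le1,\ \|\zeta^-\|_\infty\le1,\ |\eta_0|\le\mu h\big\},
\]
under the perturbed dynamics
\begin{equation}\label{eq:pert}
(\log z_j)'=\frac{\ii\,\overline m_j}{s_j}+e_j(t)+\mathbf 1_{\{j=n\}}\frac{P(t)}{\Gamma_nm_n}.
\end{equation}
Here, $e_j$ and $P$ are continuous, $P$ is real, and $|e_j|,|P|\le\eps^{\lambda+2}$. By \eqref{eq:dE}, the last term in \eqref{eq:pert} lowers $\cE_0$ at the rate $P$.

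\begin{lemma}\label{lem:hyp}
If $\lambda$, and then $k$, are large enough, then $\|\xi\|_\infty=O_\ast(\eps)$ on $\cB$. While a solution of \eqref{eq:pert} lies in $\cB$, it satisfies $\ell_0'=O_\ast(\eps)$, $\eta_0'=O_\ast(\eps^{\lambda+1})$ and
\begin{equation}\label{eq:hyp}
\big|(\zeta_j^\pm)'\mp\Lambda_j\zeta_j^\pm\big|\le\tfrac12\Lambda_j,\qquad \Lambda_j:=2k\mu\,\Omega_{j+2}.
\end{equation}
\end{lemma}

\begin{proof}
On $\cB$, we have $|\tilde\sigma_j-\sigma^\ast|\le h$ and $\|\eta\|_\infty\le\mu h$. By \eqref{eq:eta}, $\|\tilde\xi-\xi^\ast\|_\infty\le2\mu h$, and hence $\|\xi\|_\infty=O_\ast(\eps)$.

\textbf{Step 1:} We claim that the two perturbations in \eqref{eq:pert} change $L_j'$ and $\tilde\sigma_j'$ by $\Omega_jO_\ast(\eps^{\lambda+2})$. For the $e_l$, this follows from part (1) of proposition \ref{prop:normal}. By \eqref{eq:dE}, the term with $P$ changes $\cE_j'$ by $O(|P|)$. It affects $F_j$ and $\tilde\sigma_j$ only if $n-j$ is bounded, and then changes their derivatives by $O_\ast(|P|/\Gamma_j^2)$. In view of \eqref{eq:capacity}, we have $|P|/\Gamma_j^2=\Omega_jO_\ast(\eps^{\lambda+2})$, which proves the claim.

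\textbf{Step 2:} Write $\gamma_0=\kappa^2+\lambda^{-1}$. Part (3) of proposition \ref{prop:normal}, $Y_j(\xi^\ast)=0$ and \eqref{eq:eta} give
\[
\tilde\sigma_j'=2k\,\Omega_{j+2}\big(\eta_{j+1}+O(\gamma_0)\mu h\big).
\]
We have used that $O_\ast(\eps^{\lambda+1})$ is negligible compared with $\gamma_0\mu h$, for large $k$.

Next, $c\sin\sigma_i=|c|\,(\tilde\sigma_i-\sigma^\ast+O_\ast(\eps))$, and $O_\ast(\eps)$ is negligible compared with $\gamma_0h$. By part (2),
\[
L_j'=\frac{\Omega_j}{C_j}(\tau_{j-2}-\tau_{j-1})+\Omega_jO_\ast(\eps^{\lambda+2}).
\]
The coefficient of $\tau_{j-1}$ is $\kappa^2$ times that of $\tau_{j-2}$, and $\Omega_{j+1}\le2\Omega_{j+2}/\lambda$. Therefore,
\[
\eta_{j+1}'=L_{j+2}'-L_{j+1}'=c_1\eps^{\lambda+1}\,\Omega_{j+2}\big(\tilde\sigma_j-\sigma^\ast+O(\gamma_0)h\big).
\]
As $c_1\eps^{\lambda+1}=2k\mu^2$, we arrive at $(\zeta_j^\pm)'=\Lambda_j(\pm\zeta_j^\pm+O(\gamma_0))$. By \eqref{eq:ratios}, we can fix $\lambda$ so large that the last error is at most $1/2$.

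The bound on $\eta_0'=L_1'-L_0'$ follows from the same formula for $L_j'$. The bound on $\ell_0'$ follows directly from \eqref{eq:pert}.
\end{proof}

\begin{lemma}\label{lem:init}
There is a continuous map from $\zeta\in[-1,1]^{n-1}$ to configurations in $\cB$, for which $\zeta^+=\zeta$, $\zeta^-=0$ and $\eta_0=\ell_0=0$.
\end{lemma}

\begin{proof}
Set $\ell_0=\theta_0=\chi_{n-1}=0$. The recursion $\chi_j=(\chi_{j+1}+\sigma_j)/\lambda$ then expresses $\chi$ as a linear function of $\sigma$, with norm at most $1$ for $\|\cdot\|_\infty$. By part (1) of proposition \ref{prop:normal}, the map $(\xi,\sigma)\mapsto(\tilde\xi,\tilde\sigma)$ is $O_\ast(\eps)$-close to the identity in $C^1$, for this norm. The prescribed data determine $\tilde\sigma$ and, by \eqref{eq:eta}, $\tilde\xi=O_\ast(\eps)$. The contraction principle gives a preimage which depends continuously on $\zeta$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

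\subsection{The scheme}
Let $\delta_j=\delta_\ast\lambda^{-\beta j}$, where $\delta_\ast\le\eps^{\lambda+2}$ is chosen small after all other parameters. Fix a continuous function $P$ on $\R$ with $|P|\le\eps^{\lambda+2}$.

Given a configuration from lemma \ref{lem:init}, we replace each vortex of ring $j$ by a uniform patch $\omega_{j,l}$ with the same circulation and centre, supported on a disc of radius $\delta_j\rho^j$. We evolve the patches by
\begin{equation}\label{eq:scheme}
\partial_t\omega_{j,l}+(u^n+u^c+V_{j,l})\cdot\nabla\omega_{j,l}=0,\qquad u^n=K\ast\omega^n,\quad\omega^n=\sum_{j,l}\omega_{j,l}.
\end{equation}
Here, $u^c=2\pi(\sum_{j>n}\Gamma_j)K$ is the field of the central vortex. From now on, $z_j(t)$ denotes the centre of mass of $\omega_{j,0}$. The spatially constant drifts are
\[
V_{j,l}=0\quad(j<n),\qquad V_{n,l}=e^{2\pi\ii l/k}\,\frac{P\,z_n}{\Gamma_nm_n}.
\]

As long as the patches avoid the origin and the centres are near $\cU$, the field $u^c$ is smooth on the patches and the drifts are Lipschitz functions of the centres. The usual Lagrangian proof of Yudovich's theorem \cite{MP} therefore gives a unique solution of \eqref{eq:scheme}, which depends continuously on the initial centres. By uniqueness, the solution keeps its $k$-fold symmetry.

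\subsection{Confinement of the patches}
Ring $j$ completes a number of revolutions of order $\lambda^j$ in unit time. We thus need a confinement estimate over long times. The following one is proved in appendix \ref{app:confine}.

\begin{lemma}\label{lem:confine}
For $\vartheta\in(0,2/3)$, there are $b,\delta_0>0$ with the following property. Let $\delta<\delta_0$, $B=\delta^{-b}$ and $T\le\delta^{-2/3+\vartheta}$. Let $\varrho(t)$ be a patch of mass one with centre of mass $X(t)$, which is initially uniform on a disc of radius $\delta$ and is transported by
\[
\gamma K\ast\varrho+\nabla^\perp\psi(x,t)+V(t),\qquad B^{-1}\le\gamma\le B .
\]
Assume that for $t\le T$, the patch lies in the closed disc of radius $\delta^{1/3}$ around $X(t)$, and that $|\nabla\psi|$, $|\nabla^2\psi|$, $|\nabla^3\psi|$, $|\partial_t\nabla^2\psi|$ and $|V|$ are at most $B$ on this disc. Then, for $t\le T$, the patch lies within distance $\frac12\delta^{1/3}$ of $X(t)$, and $\int|x-X|^2\varrho\,dx\le16\,\delta^2$.
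\end{lemma}

We call a solution of \eqref{eq:scheme} \emph{confined}, if each patch of ring $j$ lies within distance $\delta_j^{1/3}\rho^j$ of its centre, for every $j$.

\begin{lemma}\label{lem:centres}
Let $T\le1$. Assume that on $[0,T]$, a solution of \eqref{eq:scheme} is confined and its centres lie in $\cU$. Then it is confined with half the above radii, and the centres solve \eqref{eq:pert} with $|e_j|\le\delta_\ast$.
\end{lemma}

\begin{proof}
Write $r_j=|z_j|$, and let $C_k$ denote constants depending on $\lambda,\kappa,k$. On $\cU$, the ratio $r_j/\rho^j$ and its inverse are at most $B_j=e^{1+j\eps^{1/2}}$. For small $\delta_\ast$, we thus have $\delta_j^{1/3}\rho^j\le r_j/(10k)$. Fix a patch in ring $j$, and let $\psi$ be the stream function of all other patches and the central vortex.

\textbf{Step 1:} The rings $l\ge j$ and the central vortex have total circulation $O(\Gamma_j)$. Apart from the chosen patch, they lie at distance at least $r_j/C_k$ from it. A ring $i<j$ generates in the disc $|x|<r_i/2$ a harmonic velocity of size $O(\Omega_ir_i)$, which vanishes at the origin by symmetry. Summing geometric series, we obtain near the patch
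\[
|\nabla^a\psi|\le C_k\,\Omega_j\,r_j^{2-a},\qquad a=1,2,3 .
\]
Moreover, $|V_{n,l}|\le C_k\Omega_nr_n$ by \eqref{eq:capacity}.

For a patch $\omega_{l,l'}$ and a function $\varphi$ which is smooth near it, these bounds and \eqref{eq:sym} give
\[
\Big|\frac d{dt}\int\varphi\,\omega_{l,l'}\,dx\Big|\le C_k\big(\Gamma_l^2\|\nabla^2\varphi\|_{L^\infty}+\Gamma_l\Omega_lr_l\|\nabla\varphi\|_{L^\infty}\big).
\]
We apply this to $\varphi=\nabla^2\log|x-\cdot|$. The contribution of ring $l$ to $|\partial_t\nabla^2\psi|$ is at most $C_k\Omega_l^2$ if $l\le j$, and at most $C_k\Gamma_l^2/(r_lr_j^3)$ if $l>j$. Since $\kappa^2<\rho$, the sum is at most $C_k\Omega_j^2$.

\textbf{Step 2:} We now measure lengths in units of $\rho^j$, and times in units of $\lambda^{-j}=\rho^{2j}/\Gamma_j$. The patch has initial radius $\delta_j$ and circulation $2\pi/k$. The time interval has length at most $\lambda^j\le\delta_j^{-2/3+\vartheta}$, with $\vartheta=2/3-1/\beta>0$. All bounds of Step 1 become $C_kB_j^4$. This is at most $\delta_j^{-b}$, if $k$ is large and then $\delta_\ast$ is small. Lemma \ref{lem:confine} gives the improved confinement. In the original units, it bounds the normalized second moment of the patch by $16\,\delta_j^2\rho^{2j}$.

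\textbf{Step 3:} The velocity of a centre is the drift plus the mean of $\nabla^\perp\psi$ over the patch. We replace this mean by the value at the centre, and the other patches by point vortices at their centres. First moments vanish, so that only second moments contribute to the error.

A ring $l\ge j$ causes an error of at most $C_kB_l^4\lambda^l\delta_l^2\,r_j$. For a ring $l<j$, the error is a harmonic field in $|x|<r_l/2$, of size at most $C_kB_l^4\lambda^l\delta_l^2\,r_l$. It vanishes at the origin by symmetry, and so obeys the previous bound at ring $j$. Hence,
\[
|e_j|\le C_k\sum_{l\ge0}B_l^4\lambda^l\delta_l^2\le C_k\delta_\ast^2\le\delta_\ast .\qedhere
\]
\end{proof}

\subsection{Selection of the initial data}

\begin{proposition}\label{prop:select}
For every $n\ge2$, there is $\zeta\in[-1,1]^{n-1}$ such that the corresponding solution of \eqref{eq:scheme} exists on $[0,1]$, is confined, and has its centres in $\cB$.
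\end{proposition}

\begin{proof}
Consider a solution, for as long as $t\le1$, it is confined and its centres are in $\cB$. Lemmas \ref{lem:centres} and \ref{lem:hyp} apply on this interval. They show that confinement holds strictly, as do the bounds on $\ell_0$, $\xi$ and $\eta_0$ in the definition of $\cB$. By \eqref{eq:hyp}, we also have $\|\zeta^-\|_\infty\le1/2$. Thus, the solution persists with these properties until either $t=1$, or $\|\zeta^+\|_\infty=1$.

Suppose that for every $\zeta$, the equality $\|\zeta^+\|_\infty=1$ is reached at a first time $t(\zeta)\le1$. If $|\zeta_j^+|=1$ at this time, then $|\zeta_j^+|'\ge\Lambda_j/2>0$ by \eqref{eq:hyp}. This transversality, and the continuous dependence on the data, imply that $t(\zeta)$ is continuous. It vanishes on the boundary of the cube. Therefore, $\zeta\mapsto\zeta^+(t(\zeta))$ is a continuous retraction of the cube onto its boundary, which contradicts Brouwer's theorem.
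\end{proof}

\section{Convergence to a weak solution}\label{sec:limit}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\omega^n$ be the solutions given by proposition \ref{prop:select}.

\textbf{Step 1: Uniform bounds.} The $\omega^n$ are non-negative, supported in a fixed ball, and bounded in $L^1$. The patches are disjoint and keep their areas, so that
\[
\|\omega^n(t)\|_{L^p}^p\le C\sum_{j\ge0}\big(\kappa^p(\rho\lambda^{-\beta})^{2-2p}\big)^j
=C\sum_{j\ge0}\lambda^{j((p-1)(1+\alpha+2\beta)-\alpha p)} .
\]
This is finite by \eqref{eq:exponents}.

\textbf{Step 2: Consistency.} By \eqref{eq:scheme}, the error in \eqref{eq:consistent} equals
\[
\int\nabla\varphi\cdot u^c\,\omega^n\,dx+\sum_lV_{n,l}\cdot\int\nabla\varphi\,\omega_{n,l}\,dx .
\]
By symmetry, we may replace $\nabla\varphi$ by $\nabla\varphi-\nabla\varphi(0)$ in both terms. The error is then at most $C(\kappa^n+\Omega_n^{-1})\|\nabla^2\varphi\|_{L^\infty}$. Proposition \ref{prop:compact} applies, and yields a weak solution $u=K\ast\omega$ which satisfies (1).

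\textbf{Step 3: Transport.} Ring $j$ stays in a compact annulus which does not depend on $n$, and these annuli shrink to the origin as $j\to\infty$. On compact subsets of $\R^2\setminus\{0\}$, the vorticities are therefore uniformly bounded. On such sets, the $u^n$ are uniformly log-Lipschitz and converge uniformly to $u$, while $u^c\to0$.

After passing to a subsequence, the initial discs converge. The trajectories in each patch then converge uniformly to those of $u$. The distances between different patches have lower bounds independent of $n$, and the rings $j>J$ have mass $O(\kappa^J)$. This proves (2).

\textbf{Step 4: Energy.} Let $\Psi$ be the stream function of $u^n+u^c$, and set
\[
E^n(t)=E(\omega^n(t))-\Big(\sum_{j>n}\Gamma_j\Big)\int\log|x|\,\omega^n(t)\,dx .
\]
The second term tends to zero by Step 1. From \eqref{eq:scheme}, we obtain
\[
(E^n)'=-\sum_lV_{n,l}\cdot\int\nabla\Psi\,\omega_{n,l}\,dx .
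\]
By \eqref{eq:pert}, the mean of $\nabla^\perp\Psi$ over $\omega_{n,0}$ is $z_n(\ii\overline m_n/s_n+e_n)$. The mean of $\nabla\Psi$ is thus $z_n(\overline m_n/s_n-\ii e_n)$, and
\[
(E^n)'=-2\pi P(t)\big(1+O(\delta_\ast/\Omega_n)\big).
\]
The energies converge by proposition \ref{prop:compact}, and $\Omega_n\to\infty$. Hence,
\[
E(\omega(t))-E(\omega(0))=-2\pi\int_0^tP(s)\,ds .
\]

Finally, we take $P=-G'/(2\pi R^4)$ on $[0,1]$, with $R$ so large that $|P|\le\eps^{\lambda+2}$. The vorticity $\omega(x/R,t)$ again defines a weak solution, and this rescaling multiplies differences of energy by $R^4$. This proves (3).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:nonuniq}]
Take the solution of theorem \ref{thm:main} with $G(t)=-t$, and let $\overline\omega=\omega(0)$. Given $s\in[0,1]$, we mollify $\omega(s)$ and solve the Euler equations classically from time $s$. The smooth solutions have non-negative vorticity. They conserve $E$, the $L^1$ and $L^p$ norms, and $\int|x|^2\omega\,dx$, and they satisfy \eqref{eq:consistent} with $c_n=0$.

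Proposition \ref{prop:compact} and a diagonal argument give a weak solution on $[s,\infty)$, which starts from $\omega(s)$ and has constant energy. We join it to $\omega|_{[0,s]}$. The result is a weak solution, because both velocities are continuous in $L^2_{\mathrm{loc}}$.
\end{proof}

\section{Discussion}
We have shown that a sign condition on the vorticity implies neither conservation of energy nor uniqueness for weak solutions of \eqref{eq:euler}. This remains true if the vorticity is also required to lie in $L^p$ for some $p>1$, and to be transported by the flow. The mechanism differs from convex integration. No oscillations are added to correct an error, the vorticity is bounded away from a single point, and energy is carried to that point by the interaction of coherent vortices.

Our results have two limitations.
\begin{itemize}
\item The range $9/8\le p<3/2$ is not covered. The chain itself is close to the critical scaling of \cite{CLNS}, since the circulation inside radius $r$ is of order $r^{2\alpha/(1+\alpha)}$, and this exponent tends to $2/3$ as $\alpha\to1/2$. The restriction on $p$ comes only from the condition $\beta>3/2$, which we need for the confinement of the patches. With $\beta$ close to $0$, \eqref{eq:exponents} would allow any $p<3/2$.
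\item Our non-conservative solutions are not limits of smooth unforced flows with mollified data, since such limits conserve energy when $p>1$. We do not decide whether these limits can lose energy by concentration, when the initial vorticity is only a non-negative measure \cite{DM,Lan}.
\end{itemize}

\appendix

\section{Proof of the normal form, Prop.~\ref{prop:normal}}\label{app:normal}

\textbf{Step 1: Expansions.} We treat $s_j$, $w_j$ and $\overline w_j$ as independent variables. Here, $\overline m_j$ stands for $m_j$ with $\overline w$ in place of $w$, and $\Re$, $\Im$ and $\log|1-w|$ are extended in the same way. System \eqref{eq:pv} becomes
\begin{equation}\label{eq:ext}
\begin{gathered}
s_j'=-\ii(m_j-\overline m_j),\\
(\log w_j)'=\ii k\Big(\frac{\overline m_{j+1}}{s_{j+1}}-\frac{\overline m_j}{s_j}\Big),\qquad
(\log\overline w_j)'=-\ii k\Big(\frac{m_{j+1}}{s_{j+1}}-\frac{m_j}{s_j}\Big).
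\end{gathered}
\end{equation}
Formula \eqref{eq:flux} still holds, and $\cE_0$ and $\sum_j\Gamma_js_j$ are conserved. The exchange $w\leftrightarrow\overline w$ reverses time. We call a function even or odd according to its behaviour under this exchange.

A \emph{term of order $d$ near $j$} is a function $f(\xi)\,w^{\mathbf a}\,\overline w^{\mathbf b}$ with $|\mathbf a|+|\mathbf b|=d$, which involves only indices at bounded distance from $j$. We require $f$ to be analytic and $O_\ast(1)$ on a polydisc around $0$, whose radius does not depend on $k$. An \emph{expansion} is a sum of boundedly many terms of order at most $\lambda+1$, and a remainder of higher order which is $O_\ast(\eps^{\lambda+2})$ on $\cU$. We will perform a bounded number of operations on expansions. All bounds on distances, radii and numbers of terms will thus depend only on $\lambda$ and $\kappa$.

The monomial $w_{il}$ has order $l-i$, while the ratios of the $\Gamma$'s and of the $s$'s for rings $i$ and $l$ are at most $C^{l-i}$. By \eqref{eq:flux} and \eqref{eq:ext}, it follows that $\cE_j'/(\Gamma_j^2\Omega_j)$ has an expansion, without a term of order zero. Likewise, if $X$ is a term near $j$, then $X'/\Omega_j$ has an expansion, and
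\[
X'=\ii k\sum_i(\mathbf a_i-\mathbf b_i)(\Omega_{i+1}-\Omega_i)\,X+\text{higher orders}.
\]
At $\xi=0$, the sum is a non-zero multiple of $\sum_i(\mathbf a_i-\mathbf b_i)\lambda^i$. We call $X$ \emph{resonant} if this number vanishes. If $X$ is not resonant, we can divide by the sum on a smaller polydisc. Hence, $\Omega_jX$ is the time derivative of another term, up to higher orders.

If $X$ is resonant and $\mathbf a\ne\mathbf b$, then the first non-zero entry of $\mathbf a-\mathbf b$ is a multiple of $\lambda$, and there is a second non-zero entry. Consequently, the only resonant monomials of order at most $\lambda+1$ are those with $\mathbf a=\mathbf b$, and
\[
w_i^\lambda\,\overline w_{i+1},\qquad \overline w_i^\lambda\,w_{i+1}.
\]

\textbf{Step 2: The energies.} We remove the non-resonant terms of $\cE_j'$ order by order, by adding terms to $\cE_j$. Since $\cE_j'$ is odd, the corrections are even and the derivative stays odd at each stage. In particular, no term with $\mathbf a=\mathbf b$ occurs. We obtain a real function $F_j$, which is a sum of terms of orders $1,\dots,\lambda+1$, such that
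\begin{equation}\label{eq:res}
(\cE_j+\Gamma_j^2F_j)'=\Gamma_j^2\Omega_j\Big(\sum_if_{ji}(\xi)\Im(w_i^\lambda\overline w_{i+1})+\text{remainder}\Big).
\end{equation}
We set $\tilde\cE_j=\cE_j+\Gamma_j^2F_j$ and $\tilde\cE_{n+1}=0$, and we \emph{define}
\[
\tilde\ell_j=-(\tilde\cE_j-\tilde\cE_{j+1})/(\Gamma_jM_j).
\]
Then $\tilde\ell_j-\ell_j$ has an expansion without a term of order zero. The assertions of (1) on $\tilde\ell_j$ and $F_j$ follow, since a derivative in $(\xi,\chi)$ costs only powers of $k$. On $\cU$, we have $\Im(w_i^\lambda\overline w_{i+1})=\eps^{\lambda+1}(\sin\sigma_i+O_\ast(\|\xi\|_\infty))$. To prove (2), it remains to compute $f_{ji}(0)$.

\textbf{Step 3: The resonant coefficient.} Fix $i$, and set all the variables $w,\overline w$ to zero, except for $x=w_i$ and $y=\overline w_{i+1}$. This subspace is invariant under \eqref{eq:ext}. We relabel the rings $i,i+1,i+2$ as $0,1,2$. The other $s_l$ are constant, and
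\begin{gather*}
s_0'=-\ii\Gamma_1g(x),\qquad s_1'=\ii\Gamma_0g(x)+\ii\Gamma_2g(y),\qquad s_2'=-\ii\Gamma_1g(y),\\
(\log x)'=\ii k\Big(\frac{M_1+\Gamma_2g(y)}{s_1}-\frac{M_0}{s_0}\Big),\qquad
(\log y)'=-\ii k\Big(\frac{M_2}{s_2}-\frac{M_1-\Gamma_0g(x)}{s_1}\Big).
\end{gather*}
Let $s_l^0$ be values with $\xi=0$. In this step, $\Omega_l$ denotes $M_l/s_l^0$, and $\varpi=k(\Omega_1-\Omega_0)$.

Introduce formal variables $A,B$ with $A'=\ii\varpi A$ and $B'=-\ii\lambda\varpi B$. No monomial of degree $1,\dots,\lambda$ in $A,B$ has zero time derivative. Degree by degree, we can therefore find polynomials $s_l$, $x/A$, $y/B$, with constant terms $s_l^0,1,1$, which solve the system up to degree $\lambda$. For a function $X$ of the variables, let $[X]$ be the coefficient of $A^\lambda B$ after this substitution.

We have $(A^\lambda B)'=0$. If $X$ is a term of positive order, the defect of the approximate solution enters $X'$ only in degree $\lambda+2$ or higher, and hence $[X']=0$. In the same way, $[\ell_l']=[s_l']/(2s_l^0)$. With $t_l=\Gamma_l[s_l']/2$, it follows that
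\[
[\tilde\cE_j']=-\sum_{l\ge j}\Omega_lt_l .
\]
The two conservation laws give $\sum t_l=\sum\Omega_lt_l=0$, so that $(t_0,t_1,t_2)=(\lambda,-\lambda-1,1)\,t_2$. Thus,
\[
[\tilde\cE_1']=\Omega_1t_2,\qquad[\tilde\cE_2']=-\Omega_2t_2,
\]
and $[\tilde\cE_j']=0$ for all other $j$. Moreover, $t_2=c\,\Gamma_1\Gamma_2/(2\ii)$, where $c$ is the coefficient of $A^\lambda$ in $y/B$ at $B=0$. Comparison with \eqref{eq:res} gives the formula in (2). By scaling, $c$ does not depend on $i$.

To find $c$, we set $B=0$ and write $D=A\partial_A$. The equations become
\begin{gather*}
\varpi Ds_0=-\Gamma_1g(x),\qquad\varpi Ds_1=\Gamma_0g(x),\\
D\log\frac xA=\frac k\varpi\Big(\frac{M_1}{s_1}-\frac{M_0}{s_0}\Big)-1,\qquad
D\log\frac yB=\frac k\varpi\Big(\frac{M_1-\Gamma_0g(x)}{s_1}-\Omega_1\Big).
\end{gather*}
All coefficients are real. As $k\to\infty$, we have $\varpi\to\infty$, while $k/\varpi$ converges. By induction on the degree, $s_l\to s_l^0$ and $x\to A$ coefficientwise. The last equation therefore tends to $D\log(y/B)=-\nu g(A)$, where
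\[
\nu=\lim_{k\to\infty}\frac{\lambda\,\Gamma_0}{(\lambda-1)M_1}=\frac{2\lambda(1-\kappa)}{(\lambda-1)\kappa(1+\kappa)} .
\]
Its solution is $y/B=(1-A)^\nu$, and so $c\to(-1)^\lambda\binom\nu\lambda$. Since $\kappa$ is transcendental, $\nu$ is not an integer, and this limit is not zero.

\textbf{Step 4: The angles.} We have $\theta_j'=\Re m_j/s_j$. Hence, $\sigma_j'/\Omega_{j+2}$ has an expansion, whose term of order zero is
\[
k\Big((1+\lambda^{-1})e^{2\xi_{j+1}}-\lambda^{-1}e^{2\xi_j+2\xi_{j+1}}-1\Big)=2k\big(\xi_{j+1}-\xi_j/\lambda+O(\|\xi\|_\infty^2)\big).
\]
We treat the orders $d=0,\dots,\lambda$ in turn. The non-resonant terms of order $d$ are removed by adding terms to $\sigma_j$, as in Step 2. The resonant ones have $\mathbf a=\mathbf b$. On $\cU$, such a term contributes to $\sigma_j'$ the function
\[
\Omega_{j+2}\,f(\xi)\prod_i\eps^{2\mathbf a_i}e^{2k\mathbf a_i\xi_i},
\]
which depends only on $\ell$. We replace it by the same function of $\tilde\ell$. By Taylor's formula and the expansion of $\tilde\ell-\ell$, the difference is $\Omega_{j+2}$ times an expansion with terms of order greater than $d$.

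After the last stage, the functions of $\tilde\ell$ add up to $2k\tilde\Omega_{j+2}Y_j(\tilde\xi)$, and the rest is $\Omega_jO_\ast(\eps^{\lambda+1})$. The terms of positive order contribute $O_\ast(\eps)$ to $Y_j$ and to its derivatives. This proves (3), and the assertions of (1) on $\tilde\sigma_j$. \qed

\section{Proof of confinement, Lem.~\ref{lem:confine}}\label{app:confine}

The combination of an energy estimate with a corrected distance function is taken from Meyer \cite{Meyer}, and the iteration in Step 2 from Iftimie, Sideris and Gamblin \cite{ISG}. We give a complete proof, as we need uniformity in the external field. We write $\lesssim$ for inequalities up to a factor $CB^C$, with $C$ absolute. The exponent $b$ is chosen so small that this factor is at most $\delta^{-\vartheta/4}$.

Let $z(t)$ be the position, relative to $X(t)$, of a particle chosen uniformly in the patch. Let $\tilde z$ be an independent copy, and denote expectations by $\langle\cdot\rangle$. Set $I=\langle|z|^2\rangle$, $v(z)=(K\ast\varrho)(X+z)$ and
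\[
\Psi(z,t)=\psi(X+z,t)-\psi(X,t)-\nabla\psi(X,t)\cdot z .
\]
Since $\langle v\rangle=0$, we have $|X'|\le2B$. Hence, $|\Psi|+|z||\nabla\Psi|+|\partial_t\Psi|\lesssim|z|^2$, and
\[
z'=\gamma v(z)+\nabla^\perp\Psi(z,t)+d(t),\qquad d=-\langle\nabla^\perp\Psi\rangle .
\]
Since $\langle z\rangle=0$, Taylor's formula gives $|d|\lesssim I$.

\textbf{Step 1: The second moment.} Let $H=-\langle\log|z-\tilde z|\rangle$. Then
\[
H'=4\pi\langle v^\perp\cdot z'\rangle=4\pi\langle v\cdot\nabla\Psi\rangle,\qquad
\langle\Psi\rangle'=\gamma\langle v\cdot\nabla\Psi\rangle+\langle\partial_t\Psi\rangle+d\cdot\langle\nabla\Psi\rangle .
\]
With $\overline I=\sup_tI$, it follows that $|H(t)-H(0)|\lesssim(1+T)\overline I$.

Let $\pi_t(r)$ be the probability that $|z-\tilde z|<r$ at time $t$. By the Riesz rearrangement inequality \cite{LL}, $\pi_t(r)\le\pi_0(r)$. Furthermore, $\pi_0(r)=1$ for $r\ge2\delta$. Therefore,
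\[
H(0)-H(t)=\int_0^\infty(\pi_0(r)-\pi_t(r))\frac{dr}r\ge(1-\pi_t(4\delta))\log2 .
\]
Using $|z|\le\delta^{1/3}$, we obtain
\[
I=\tfrac12\langle|z-\tilde z|^2\rangle\le8\delta^2+2\delta^{2/3}(1-\pi_t(4\delta))\le8\delta^2+\delta^{\vartheta/2}\overline I .
\]
Thus, $\overline I\le16\delta^2$.

\textbf{Step 2: The mass far from the centre.} Let $h=\log|z|+2\pi\Psi/\gamma$. Then $\gamma K+\nabla^\perp\Psi=\frac\gamma{2\pi}\nabla^\perp h$. Along a trajectory, we therefore have
\begin{equation}\label{eq:h}
h'=\partial_th+\nabla h\cdot\big(\gamma(v-K)(z)+d\big).
\end{equation}
Moreover, $|h-\log|z||+|\partial_th|\lesssim\delta^{2/3}$, and $|\nabla^ah|\le C|z|^{-a}$ for $a=1,2$.

Let $m(R)$ be the supremum in time of the probability that $|z|\ge R$, so that $m(R)\le16\delta^2/R^2$. For $R_0:=\delta^{1/3+\vartheta/8}\le R\le\delta^{1/3}/8$, choose a smooth cut-off $\varphi=\chi(h-\log R)\in[0,1]$, which vanishes for $|z|\le2R$ and equals $1$ for $|z|\ge8R$. We estimate
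\[
\langle\nabla\varphi\cdot(v-K)(z)\rangle=\big\langle\nabla\varphi(z)\cdot(K(z-\tilde z)-K(z))\big\rangle
\]
in three parts.
\begin{itemize}
\item On $|\tilde z|<R$, we expand $K(z-\tilde z)$ to first order. Since $\langle\tilde z\rangle=0$, the first moment of $\tilde z$ over this set is at most $I/R$. The contribution is at most $CIR^{-4}m(R)$.
\item On $|\tilde z|\ge R$, the term with $K(z)$ is at most $CR^{-2}m(R)^2$.
\item On $|\tilde z|\ge R$, the term with $K(z-\tilde z)$ can be symmetrized over $|z|,|\tilde z|\ge R$. It is also at most $CR^{-2}m(R)^2$.
\end{itemize}
Together with \eqref{eq:h}, this gives $|\langle\varphi\rangle'|\lesssim(\delta^{2/3}+\delta^2R^{-4})\,m(R)$. Initially, $\langle\varphi\rangle=0$. Since $T(\delta^{2/3}+\delta^2R_0^{-4})\le2\delta^{\vartheta/2}$, we conclude that
\[
m(8R)\le\delta^{\vartheta/8}m(R).
\]
After $N=\lceil80/\vartheta\rceil$ iterations, we have $m(R_1)\le\delta^{10}$ for $R_1=8^NR_0$.

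\textbf{Step 3: The support.} Let $|z|\ge2R_1$. The part of the patch outside $B_{R_1}(X)$ has mass at most $\delta^{10}$ and density at most $\delta^{-2}$. It thus generates a velocity of size at most $C\delta^4$. Expanding the contribution of the rest as in Step 2, we find
\[
|(v-K)(z)|\le C(\delta^2R_1^{-3}+\delta^4).
\]
By \eqref{eq:h}, we have $|h'|\lesssim\delta^{2/3}+\delta^2R_1^{-4}$ while $|z|\ge2R_1$. Hence, $h$ changes by at most $\delta^{\vartheta/8}$ during any excursion into this region, and no particle reaches $|z|=4R_1$. For small $\delta$, we have $4R_1\le\frac12\delta^{1/3}$. \qed

\begin{thebibliography}{99}

\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, and A.~I. Neishtadt. \emph{Mathematical aspects of classical and celestial mechanics}. Springer, third edition, 2006.

\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934, 2024.

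\bibitem{CLNS} A.~Cheskidov, M.~C. Lopes~Filho, H.~J. Nussenzveig~Lopes, and R.~Shvydkoy. Energy conservation in two-dimensional incompressible ideal fluids. \emph{Comm. Math. Phys.}, 348:129--143, 2016.

\bibitem{CCS} G.~Ciampa, G.~Crippa, and S.~Spirito. Strong convergence of the vorticity for the 2D Euler equations in the inviscid limit. \emph{Arch. Ration. Mech. Anal.}, 240:295--326, 2021.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.}, 181:39--113, 2010.

\bibitem{Delort} J.-M. Delort. Existence de nappes de tourbillon en dimension deux. \emph{J. Amer. Math. Soc.}, 4:553--586, 1991.

\bibitem{DRP} L.~De~Rosa and J.~Park. No anomalous dissipation in two-dimensional incompressible fluids. Preprint, 2024.

\bibitem{DM} R.~J. DiPerna and A.~J. Majda. Concentrations in regularizations for 2-D incompressible flow. \emph{Comm. Pure Appl. Math.}, 40:301--345, 1987.

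\bibitem{ELN} T.~M. Elgindi, M.~C. Lopes~Filho, and H.~J. Nussenzveig~Lopes. Absence of anomalous dissipation for vortex sheets. Preprint, 2025.

\bibitem{Galeati} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100, 2026.

\bibitem{GP} F.~Grotto and U.~Pappalettera. Burst of point vortices and non-uniqueness of 2D Euler equations. \emph{Arch. Ration. Mech. Anal.}, 245:89--125, 2022.

\bibitem{ISG} D.~Iftimie, T.~C. Sideris, and P.~Gamblin. On the evolution of compactly supported planar vorticity. \emph{Comm. Partial Differential Equations}, 24:1709--1730, 1999.

\bibitem{Lan} S.~Lanthaler. On concentration in vortex sheets. \emph{Partial Differ. Equ. Appl.}, 4, 2023.

\bibitem{LMP} S.~Lanthaler, S.~Mishra, and C.~Par\'es-Pulido. Statistical solutions of the incompressible Euler equations. arXiv:1909.06615, 2019.

\bibitem{LMP2} S.~Lanthaler, S.~Mishra, and C.~Par\'es-Pulido. On the conservation of energy in two-dimensional incompressible flows. \emph{Nonlinearity}, 34:1084--1135, 2021.

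\bibitem{LL} E.~H. Lieb and M.~Loss. \emph{Analysis}. American Mathematical Society, second edition, 2001.

\bibitem{Majda} A.~J. Majda. Remarks on weak solutions for vortex sheets with a distinguished sign. \emph{Indiana Univ. Math. J.}, 42:921--939, 1993.

\bibitem{MB} A.~J. Majda and A.~L. Bertozzi. \emph{Vorticity and incompressible flow}. Cambridge University Press, 2002.

\bibitem{MP} C.~Marchioro and M.~Pulvirenti. \emph{Mathematical theory of incompressible nonviscous fluids}. Springer, 1994.

\bibitem{Mengual} F.~Mengual. Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{Meyer} D.~Meyer. Long time confinement of multiple concentrated vortices. arXiv:2506.01477, 2025.

\bibitem{Sz} L.~Sz\'ekelyhidi, Jr. Weak solutions to the incompressible Euler equations with vortex sheet initial data. \emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

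\bibitem{Vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426 and arXiv:1805.09440, 2018.

\bibitem{Waz} T.~Wa\.zewski. Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires. \emph{Ann. Soc. Polon. Math.}, 20:279--313, 1947.

\bibitem{Yud} V.~I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}

\end{document}
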